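# The sum-of-squares value of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge3$. For every local optimization problem, we determine the best bound that constant-degree sum-of-squares (SoS) certifies on a random $d$-regular graph. It is the optimum of the problem over the invariant processes on the $d$-regular tree that satisfy the Ramanujan bound. The same holds on all near-Ramanujan graphs of large girth. This gives SoS lower bounds at every constant degree for Max-Cut, Max-$q$-Cut and independent set. For Max-Cut and independent set we obtain closed formulas whenever $d-1$ is a square.

## 1. Introduction

### Previous work

Degree-2 SoS on random regular graphs is well understood, through Montanari and Sen [MS] for Max-Cut and Banks, Kleinberg and Moore [BKM] for colouring. Musipatla, O'Donnell, Schramm and Wu [MOSW] identified the degree-2 value of a large class of random Boolean 2CSPs with the value of a program on an infinite graph. The best results at higher degree are the following.

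* Mohanty, Raghavendra and Xu [MRX] proved that the **degree-4** value of Max-Cut on a random $d$-regular graph is at least $\frac12+\frac{\sqrt{d-1}}d\,(1-\varepsilon-O_\varepsilon(d^{-1/2}))$. They conjectured that the spectral value $\frac12+\frac{\sqrt{d-1}}d$ is attained for every $d$.
* Kothari, Potechin and Xu [KPX], following [JPRTX], proved a degree-$2k$ lower bound of $\Omega(n/(k^4\sqrt a))$ for independent set in $G(n,a/n)$, for large constant $a$.
* Xu [Xu] proved higher-degree lower bounds for independent set in random regular graphs whose degree is at least polylogarithmic in $n$.
* For fixed $d$, Bandeira et al. [BBKMW] and Kunisky and Yu [KY] derived certification lower bounds conditional on conjectures about planted models. Their semidefinite evidence has degree 2 in the labels.

Proving higher-degree SoS lower bounds on random regular graphs of constant degree is listed as open by Yu [Yu, Open Question 2]. We prove such bounds at every constant SoS degree, together with matching upper bounds.

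### Definitions

Fix $d\ge3$ and a finite alphabet $\Sigma$, and put $\rho=2\sqrt{d-1}$. Let $T$ be the $d$-regular tree, with root $o$ and a neighbour $o'$. For a finite $d$-regular graph $G$, let $\lambda(G)$ be the norm of its adjacency matrix on mean-zero vectors.

A function on $\Sigma^T$ is *local* if it depends on finitely many coordinates. An *observable* is a local function $f$ invariant under the automorphisms fixing $o$. Moving the root to $v$ gives a function $f_v$. A *process* is an $\operatorname{Aut}(T)$-invariant probability measure on $\Sigma^T$. It is *Ramanujan* if
$$|\operatorname{Cov}(f_o,f_{o'})|\le \tfrac\rho d\operatorname{Var}(f_o)\qquad\text{for every observable }f.$$
This is the Ramanujan condition for graphings of Backhausz, Szegedy and Virág [BSV]. For a local function $h$, put
$$\operatorname{Ram}_d(h)=\sup\{\mathbb E_\mu h:\ \mu\text{ a Ramanujan process}\}.$$

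For $x\in\Sigma^{V(G)}$, let $\mu_x$ be the law of $x\circ\phi$, where $\phi:T\to G$ is a uniformly random covering map. The objective on $G$ is $h_G(x)=\mathbb E_{\mu_x}h$. For example, $h=\mathbf 1[x_o\ne x_{o'}]$ gives the fraction of edges cut.

A function of $x$ has *degree at most $k$* if it is a sum of functions of at most $k$ coordinates each. A *degree-$2k$ pseudoexpectation* is a linear functional $\tilde{\mathbb E}$ on functions of degree at most $2k$, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le k$. Let $\operatorname{SoS}_{2k}(G,h)$ be the maximum of $\tilde{\mathbb E}h_G$. We always take $k$ at least the number of coordinates on which $h$ depends.

### Results

**Theorem 1.** Let $h$ be local and $\varepsilon>0$.

(a) For every $k$ there are $g,\eta>0$ such that every $d$-regular $G$ with girth at least $g$ and $\lambda(G)\le\rho+\eta$ has $\operatorname{SoS}_{2k}(G,h)\ge \operatorname{Ram}_d(h)-\varepsilon$.

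(b) There are $k_0$ and $\eta>0$ such that every $d$-regular $G$ with $\lambda(G)\le\rho+\eta$ has $\operatorname{SoS}_{2k_0}(G,h)\le \operatorname{Ram}_d(h)+\varepsilon$.

(c) Both conclusions hold with high probability for a random $d$-regular graph, in the uniform model and in the pairing model.

Thus $\operatorname{Ram}_d(h)$ is the limit of the SoS value as $n\to\infty$ and then $k\to\infty$. We call it the *SoS limit*.

**Corollary 2.**

1. The SoS limit is at least $\max_x h_H(x)$ for every finite $d$-regular multigraph $H$ with $\lambda(H)\le\rho$.
2. Let $N=d+\lfloor\rho\rfloor$ and $\Delta=\operatorname{dist}(\rho,d+2\mathbb Z)$. The SoS limit of Max-Cut lies between
$$\frac{2\lfloor N^2/4\rfloor}{dN}\qquad\text{and}\qquad \frac12+\frac{\sqrt{d-1}}d-\frac{\Delta^2}{2d(d+\rho)}.$$
These coincide when $d-1$ is a square. The SoS limit equals the spectral bound if and only if $d-1$ is an odd square.
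3. The SoS limit of the independence ratio, with the edge constraints imposed exactly, lies between $\lfloor\rho\rfloor/(d+\lfloor\rho\rfloor)$ and Hoffman's bound $\rho/(d+\rho)$.
4. For $q\ge3$, the SoS limit of Max-$q$-Cut is $1$ if $d\le4(q-1)^2-(q-1)$, and is less than $1$ if $d\ge4(q-1)^2-1$. For $q=3$ it is $1$ exactly when $d\le14$.

For example, the SoS limit of Max-Cut is $8/9$ for $d=5$ and $4/5$ for $d=10$. Part 1 proves unconditionally, for SoS and local objectives, the principle behind [KY]: a single Ramanujan graph obstructs certification on random graphs. Part 2 proves the conjecture of [MRX], at every constant SoS degree, when $d-1$ is an odd square. For every other $d$, some constant SoS degree beats the spectral bound.

We also remove the loss in $k$ from the bound of [KPX].

**Corollary 3.** For every $\varepsilon>0$ there is $a_0$ such that, for all fixed $a\ge a_0$ and all fixed $k$, the degree-$2k$ relaxation of independent set on $G(n,a/n)$ has value at least $(2-\varepsilon)n/\sqrt a$ with high probability.

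We give no rate at which $k$ may grow with $n$. Corollary 2(4) concerns colouring all but an arbitrarily small fraction of the edges properly, not exact colourability.

### Method

We follow the key idea of [MOSW]: solve the problem on the infinite tree, transfer the upper bound spectrally, and paste a finite-range near-optimal solution into the finite graph. At higher degree we paste *cumulants*, which keeps the moments consistent automatically.

Section 4 approximates any Ramanujan process by one whose cumulants can be truncated. The averaging used there is modelled on Arveson's quasicentral approximate units [Arv]. Section 5 proves positivity of the pasted solution, using Haagerup's inequality [Haa] with the power trick and a cluster decomposition of the kind used for $N$-body operators. Pseudomoments given by sums over forests appear, in a different setting, in [Kun].

## 2. A non-backtracking estimate

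**Lemma 4.** Let $J$ be a self-adjoint unitary and $Q$ an orthogonal projection on a Hilbert space, and put $B=J(dQ-1)$. If $d\|QJQ\|\le\rho$, then
$$\|B^\ell\|\le C_d(\ell+1)(d-1)^{\ell/2}.$$
For a sequence with $\limsup d\|QJQ\|\le\rho$, the same bound holds for $\limsup\|B^\ell\|$, for each fixed $\ell$.

*Proof.* Put $A=dQJQ$ and $X_\ell=B^\ell Q$. From $BQ=(d-1)JQ$ and $BJQ=JA-Q$ we get $X_{\ell+2}=X_{\ell+1}A-(d-1)X_\ell$. Hence, for $\ell\ge1$,
$$X_\ell=X_1u_{\ell-1}(A)-(d-1)X_0u_{\ell-2}(A),\qquad u_j(z)=(d-1)^{j/2}U_j(z/\rho).$$
Here $U_j$ is the Chebyshev polynomial of the second kind, so $|U_j|\le j+1$ on $[-1,1]$. This gives the bound for $X_\ell$, and its limiting form follows by continuity. Finally, $B^{\ell+1}=\frac d{d-1}X_{\ell+1}-B^\ell J$, and we sum a geometric series. ∎

On the directed edges of a $d$-regular graph, let $J$ be reversal and let $Q$ project onto functions of the tail. Then $B$ is the non-backtracking operator, and $dQJQ$ is the adjacency operator. On $T$ the latter has norm $\rho$, and the distance-$\ell$ matrix is $A_\ell=dQB^{\ell-1}JQ$ for $\ell\geq1$. So on $T$,
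$$\|A_\ell\|\le C(\ell+1)(d-1)^{\ell/2}.\tag{1}$$

## 3. The upper bound

An observable $f$ and a labelling $x$ of an $n$-vertex graph $G$ define a vector $(f_v(x))_{v\in V(G)}$. Let $F$ be this vector minus its mean. Then
$$\operatorname{Var}_{\mu_x}(f_o)=\tfrac1n\|F\|^2,\qquad \operatorname{Cov}_{\mu_x}(f_o,f_{o'})=\tfrac1{dn}F^{\top}A_GF.\tag{2}$$

*Proof of Theorem 1(b).* On the compact space of all probability measures on $\Sigma^T$, consider these closed conditions:

* the linear equations expressing invariance, one for each local function and each automorphism;
* $\frac{\rho+\eta}d\operatorname{Var}(f_o)\pm\operatorname{Cov}(f_o,f_{o'})\ge0$, for each observable $f$ and each $\eta>0$.

Together they imply $\operatorname{Ram}_d(h)+\varepsilon-\mathbb Eh>0$. By compactness, finitely many of them imply it. These are polynomial conditions on the marginal $p$ on some finite ball. Add the conditions that $p$ is a probability vector, and write the whole system as $g_i(p)\ge0$.

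Schmüdgen's theorem [Sch] says that a polynomial strictly positive on a compact set $\{g_i\ge0\ \forall i\}$ has the form $\sum_I\sigma_I\prod_{i\in I}g_i$, with each $\sigma_I$ a sum of squares. Apply it to $\operatorname{Ram}_d(h)+\varepsilon-\mathbb Eh$, and substitute the marginal of $\mu_x$ for $p$.

The equations then hold identically in $x$. Each coordinate of $p$ becomes an average of indicator functions of bounded degree, hence a sum of squares. By (2), each covariance condition becomes a positive semidefinite quadratic form in $F$, provided $\lambda(G)\le\rho+\eta$ for the least $\eta$ used. So $\operatorname{Ram}_d(h)+\varepsilon-h_G$ is a sum of squares whose degree does not depend on $G$. ∎

## 4. Approximation by subcritical processes

For a finite set $S\subset T$, let $\tau(S)$ be the number of edges in its convex hull. Call a process *subcritical* if there are $\theta<(d-1)^{-1/2}$ and constants $C_j$ such that its joint cumulants satisfy
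$$|\kappa(\varphi_1(x_{v_1}),\dots,\varphi_j(x_{v_j}))|\le C_j\,\theta^{\tau(\{v_1,\dots,v_j\})}$$
for all vertices $v_i$, not necessarily distinct, and all $\varphi_i:\Sigma\to[-1,1]$.

**Proposition 5.** Every Ramanujan process $\mu$ is a weak limit of subcritical processes.

*Proof.* Fix a radius $r$ and $\delta\in(0,1)$. We build a Markov approximation of $\mu$ whose memory length is random.

**Operators.** For a directed edge $uv$, its depth-$i$ *tail branch* is the isomorphism class of the labelled depth-$i$ tree hanging from $u$ away from $v$. Its *head branch* is the tail branch of $vu$. Let $Y^i_{uv}$ be the pair of these branches.

Let $\mathcal H_i\subset L^2(\mu)$ be the space of functions of $Y^i_{oo'}$, and let $E_i$ be the orthogonal projection onto it. On the closure of $\bigcup_i\mathcal H_i$, let $J$ reverse the edge and let $Q$ average over the $d$ edges leaving $o$. These operators all preserve the mean-zero subspace. Observables are dense in the range of $Q$, so $d\|QJQ\|\le\rho$ on that subspace. Lemma 4 therefore applies there to $B=J(dQ-1)$.

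Put $\bar E=\frac1m\sum_{i=r+1}^{r+m}E_i$, which commutes with $J$. Write $\bar E=\sum_ia_i\Delta_i$, where $\Delta_0=E_0$ and $\Delta_i=E_i-E_{i-1}$. Then $|a_i-a_{i+1}|\le1/m$. Since $Q$ is self-adjoint and $Q\mathcal H_i\subset\mathcal H_{i+1}$, we have $\Delta_iQ\Delta_j=0$ for $|i-j|\ge2$. Therefore
$$[\bar E,Q]=\sum_i(a_i-a_{i+1})(\Delta_iQ\Delta_{i+1}-\Delta_{i+1}Q\Delta_i),$$
which has norm at most $2/m$. It follows that $\|(\bar EB)^s-\bar E^sB^s\|=O_s(1/m)$.

Choose $s$ with $C_d(s+1)+1\le(1+\delta)^s$, and then choose $m$ large. On mean-zero functions we get $\|(\bar EB)^s\|\le((1+\delta)\sqrt{d-1})^s$. Hence, for all $\ell$,
$$\|(\bar EB)^\ell\|\le C\big((1+\delta)\sqrt{d-1}\big)^\ell.\tag{3}$$

**The process.** Let $\pi$ be the law of $Y^{r+m}_{oo'}$, on its finite support. Let $\nu$ be the law of $(Y^{r+m}_{ow})_{w\sim o}$, which is exchangeable with marginals $\pi$. On $L^2(\pi)=\mathcal H_{r+m}$, the operator
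$$P=(1-\delta)\bar EJ+\delta\,\mathbb E_\pi$$
is a self-adjoint Markov operator. Let $W(y,y')$ be its density with respect to $\pi$.

Give each vertex $v$ a state $(y_{vw})_{w\sim v}$. On a finite subtree, let the states have density $\prod_{uv}W(y_{uv},y_{vu})$ with respect to the product of copies of $\nu$, where the product runs over undirected edges. These laws are consistent and invariant. Let $x'_v$ be the label of $v$ recorded in its state.

**Closeness to $\mu$.** For each edge, with probability at least $1-\delta$, the value $y_{vu}$ agrees to depth $r$ with the reversal of $y_{uv}$. Suppose this holds throughout the radius-$r$ ball. Under $\nu$, the depth-$(i+1)$ tail branch of $y_{uv}$ is assembled from $x'_u$ and the depth-$i$ head branches of the $y_{uw}$ with $w\ne v$.

Induct from the boundary. For $u$ at depth $r-i$ with parent $v$, the actual depth-$i$ branch of $x'$ at $u$ is the one recorded in $y_{uv}$. So the labelled ball is isomorphic to the ball recorded at $o$, whose isomorphism class has the same law as under $\mu$. An invariant law on the ball is determined by the law of its isomorphism class. Hence the two laws on the ball are at total variation distance $O_r(\delta)$.

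**Subcriticality.** The transition operator between two coordinates of one state is $D=E_{r+m}\frac{dQ-1}{d-1}E_{r+m}$. Along a path $v_0,\dots,v_\ell$, the transition from $y_{v_0v_1}$ to $y_{v_\ell v_{\ell-1}}$ is $(PD)^{\ell-1}P$. On mean-zero functions this equals
$$(1-\delta)^\ell(d-1)^{1-\ell}(\bar EB)^{\ell-1}\bar EJ.$$
By (3) and finite dimensionality, its density is $1+Z_\ell$ with $\|Z_\ell\|_\infty\le C\theta^\ell$, where $\theta=(1-\delta^2)/\sqrt{d-1}$.

Cut the hull of $v_1,\dots,v_j$ at these vertices and at its branch points. This gives at most $2j$ paths $p$, of lengths $\ell_p$. The states at the cut points have density $\prod_p(1+Z_{\ell_p})$. Replace this by the probability density $\prod_p(1+s_pZ_{\ell_p})$, with $s_p\in[0,1]$.

The cumulant becomes a polynomial of degree at most $j$ in each $s_p$. The coefficient of $\prod s_p^{a_p}$ is $O_j(\theta^{\sum a_p\ell_p})$. The polynomial vanishes when any $s_p=0$, because the two sides of $p$ are then independent and each contains some $v_i$. So only monomials with all $a_p\ge1$ occur. Setting all $s_p=1$ gives the required bound. ∎

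## 5. Pasting cumulants

Throughout this section, $G$ runs through a sequence of $d$-regular graphs with girth tending to infinity and $\limsup\lambda(G)\le\rho$. We write $n=|V(G)|$. Implied constants may depend on everything except $G$.

**Proposition 6.** If $\mu$ is subcritical, then $\liminf\operatorname{SoS}_{2k}(G,h)\ge\mathbb E_\mu h$ for every $k$.

Embed $\Sigma$ in $\{\pm1\}^b$ and fix a left inverse. Replacing $k$ by $bk$, we may work with Boolean variables $x_i$ indexed by *sites* $i\in V\times[b]$, and measure degree in these variables. Distances and hulls of sites refer to the underlying vertices.

Flip every bit of $\mu$ independently with a small probability $\zeta>0$. This changes $\mathbb E_\mu h$ by $O(\zeta)$, so it suffices to treat the flipped process, which we again call $\mu$. Flipping multiplies the cumulant $\kappa(U)$ of the distinct bits $(x_i)_{i\in U}$ by $(1-2\zeta)^{|U|}$. Thus
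$$|\kappa(U)|\le C\theta^{\tau(U)}\qquad(1\le|U|\le2k).\tag{4}$$

### 5.1. The moment matrix in the Wick basis

Let $\mathcal S$ be the family of nonempty sets of at most $k$ sites, and put $\mathcal S_0=\mathcal S\cup\{\emptyset\}$. Any real array $\alpha=(\alpha(U))_{1\le|U|\le2k}$ defines a normalized linear functional on functions of degree at most $2k$ by
$$\mathbb E_\alpha\prod_{i\in S}x_i=\sum_{\mathcal P\text{ a partition of }S}\ \prod_{U\in\mathcal P}\alpha(U).$$
In particular $\mathbb E_\kappa=\mathbb E_\mu$.

Take commuting formal variables with $y_i^2=z_i^2=0$, and discard terms of degree above $k$ in $y$ or in $z$. Write $\alpha(y)=\sum_U\alpha(U)y^U$. Define a symmetric kernel $K_\alpha$ on $\mathcal S$ and polynomials $w_S(x)$ by
$$\log\mathbb E_\alpha\prod_i(1+y_ix_i)(1+z_ix_i)=\alpha(y)+\alpha(z)+\sum_{S,S'\in\mathcal S}K_\alpha(S,S')y^Sz^{S'},$$
$$\sum_{S\in\mathcal S_0} w_S\,y^S=e^{-\alpha(y)}\prod_i(1+y_ix_i).$$
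If $S$ and $S'$ are disjoint, then $K_\alpha(S,S')=\alpha(S\cup S')$.

Each $w_S$ is $\prod_{i\in S}x_i$ plus terms of lower degree. So $\mathbb E_\alpha$ is a pseudoexpectation exactly when the matrix $M_\alpha(S,S')=\mathbb E_\alpha[w_Sw_{S'}]$ is positive semidefinite. The definitions give
$$\sum M_\alpha(S,S')y^Sz^{S'}=\exp\sum K_\alpha(U,U')y^Uz^{U'}.\tag{5}$$

For $f\in\ell^2(\mathcal S_0)$, extended by zero to larger sets, define $\iota_jf\in\ell^2(\mathcal S)^{\otimes j}$ as follows. Its value at $(U_1,\dots,U_j)$ is $f(\bigcup_aU_a)$ if the $U_a$ are disjoint, and $0$ otherwise. Then (5) reads
$$M_\alpha=\Gamma(K_\alpha),\qquad\text{where }\ \Gamma(K)=\sum_{j=0}^k\frac1{j!}\,\iota_j^*K^{\otimes j}\iota_j.\tag{6}$$
Since $\|\iota_j\|^2\le k^k$, the map $\Gamma$ is bounded and Lipschitz on every operator-norm ball, with constants independent of the set of sites.

**Lemma 7.** The entry $K_\alpha(S,S')$ is a polynomial in the $\alpha(U)$ with $U\subset S\cup S'$, whose degree and coefficients are bounded in terms of $k$. For every monomial and every split of $S\cup S'$ into two nonempty parts, some $U$ in the monomial meets both parts.

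*Proof.* The first statement follows by expanding the logarithm. Set $\alpha(U)=0$ for all $U$ meeting both parts. Then $\mathbb E_\alpha$ factorizes, the logarithm splits as a sum, and $K_\alpha(S,S')$ vanishes identically. So no monomial survives this substitution. ∎

### 5.2. A finite-range positive solution on the tree

**Lemma 8.** For $0<\vartheta<(d-1)^{-1/2}$, the kernel $\vartheta^{\tau(S\cup S')}$ is bounded on $\ell^2(\mathcal S)$ over $T$.

*Proof.* Choose a base site in each set, and split the kernel into blocks according to the base vertices $u,v$. Let $\ell=\operatorname{dist}(u,v)$. Add the remaining sites of $S$ and $S'$ one at a time. If the current hull has $e$ edges, there are at most $bd(e+1)(d-1)^j$ sites at distance $j$ from it, and each adds $j$ edges.

Since $(d-1)\vartheta^2<1$, the squared entries of the block sum to at most $C(\ell+1)^{2k}\vartheta^{2\ell}$. The norm of the kernel is therefore at most $C\sum_\ell(\ell+1)^k\vartheta^\ell\|A_\ell\|$, which is finite by (1). ∎

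**Lemma 9.** Let $\alpha(U)=\kappa(U)\mathbf 1[\operatorname{diam}U\le L]$. There is $c\in(0,1]$ such that $M_\alpha\succeq2c$ on $T$ for all large $L$.

*Proof.* In each monomial of Lemma 7, $\sum_U\tau(U)\ge\tau(S\cup S')$. By (4), both $K_\alpha$ and $K_\kappa$ are bounded entrywise by $C\theta^{\tau(S\cup S')}$, uniformly in $L$. They agree when $\tau(S\cup S')\le L$. Fix $\vartheta$ strictly between $\theta$ and $(d-1)^{-1/2}$. Lemma 8 shows that both kernels are bounded and that $\|K_\alpha-K_\kappa\|\le C(\theta/\vartheta)^L$. By (6), $M_\alpha\to M_\kappa$ in norm as $L\to\infty$.

It remains to bound $M_\kappa$ below. For finitely supported $f$, put $p_f=\sum_Sf(S)w_S$, using the polynomials of $\kappa$. Then $\|p_f\|_{L^2(\mu)}^2=\langle f,M_\kappa f\rangle\le C^2\|f\|^2$.

Let $f_j$ be the part of $f$ on sets of size $j$. It lists the degree-$j$ coefficients of $p_{f_{\le j}}$. Conditioned on the unflipped process, the bits are independent with variance $\sigma^2=4\zeta(1-\zeta)$. Expanding in the centred bits gives
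$$\sigma^j\|f_j\|\le\|p_{f_{\le j}}\|\le\|p_f\|+C\|f_{>j}\|.$$
Downward induction on $j$ yields $\|f\|\le C'\|p_f\|$. ∎

Fix such an $L$, large enough also that $\mathbb E_\alpha h=\mathbb E_\mu h$.

### 5.3. One cluster on the finite graph

Once the girth is large, each set of sites of bounded diameter in $G$ has a hull that is a tree, and it lifts isometrically to $T$. Its *type* is the $\operatorname{Aut}(T)$-orbit of the lift. Copy $\alpha$ to $G$ by type, with value zero on sets of diameter above $L$.

From now on, $K=K_\alpha$ and $M=M_\alpha$ refer to $G$. By Lemma 7, $K(S,S')=0$ unless $\operatorname{diam}(S\cup S')\le r_0:=2kL$. So each row of $K$ has boundedly many nonzero entries, each bounded. Hence $\|K\|,\|M\|\le C_0$ for a constant $C_0\ge1$.

Let $\mathcal C_R\subset\mathcal S$ consist of the sets of diameter at most $R$, and let $\mathcal T_R$ be the finite set of their types. Regard each $t\in\mathcal T_R$ as a subset of $\mathcal C_R$, so that $|t|=\Theta(n)$. Put
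$$e_t=|t|^{-1/2}\mathbf 1_t,\qquad \Pi_R=\sum_{t\in\mathcal T_R}e_te_t^*.$$
The vectors $e_t$ play the role of the trivial eigenvector of $G$.

**Lemma 10.** Fix $R$, and let $M_R$ be the compression of $M$ to $\ell^2(\mathcal C_R)$. Eventually $M_R$ commutes with $\Pi_R$, and $M_R\succeq c$ on $\ker\Pi_R$.

*Proof.* Let $X$ be an invariant kernel on $\mathcal C_R(T)$ of *range* $D$, meaning that it vanishes when the two hulls are at distance above $D$. For large girth it has a copy $X_G$ on $G$, and copying respects adjoints and any fixed product. Both $X_G$ and $X_G^*$ preserve functions of the type, so $X_G$ commutes with $\Pi_R$. We claim that
$$\limsup\|X_G(1-\Pi_R)\|\le C(D+1)^2\|X\|,\tag{7}$$
with $C$ independent of $X$ and $D$.

Split $X=\sum_{\ell\le D}X^{(\ell)}$ according to the distance between the hulls. The kernel $X_G^{(0)}$ has boundedly many nonzero entries in each row and column, so its norm is at most $C\|X\|$.

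For $\ell\ge1$, define a *flag* to be a pair $(S,e)$, where $S\in\mathcal C_R$ and $e$ is a directed edge leaving the hull of $S$. There are finitely many types $s$ of flags. Let $F_s(S,e)$ be the indicator that $(S,e)$ is a flag of type $s$. These matrices have bounded norm.

The orbit of a pair $(S,S')$ at hull distance $\ell$ is determined by $\ell$ and by the types of the two flags pointing along the connecting path. Hence
$$X_G^{(\ell)}=\sum_{s,s'}\xi_{\ell,s,s'}\,F_sB^{\ell-1}JF_{s'}^*,$$
where $B$ is the non-backtracking operator of $G$. On $T$, the value $\xi_{\ell,s,s'}$ occurs at least $(d-1)^{\ell-1}$ times in one row of $X$. So $|\xi_{\ell,s,s'}|\le(d-1)^{-(\ell-1)/2}\|X\|$.

The vector $F_{s'}\mathbf 1$ is a function of the type, so $F_{s'}^*$ maps $\ker\Pi_R$ to mean-zero functions. On those, $d\|QJQ\|=\lambda(G)$. Lemma 4 gives $\limsup\|X_G^{(\ell)}(1-\Pi_R)\|\le C(\ell+1)\|X\|$, and summing proves (7).

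If $X$ is self-adjoint, apply (7) to $X^m$, whose range is at most $m(D+R)$. Taking $m$th roots and letting $m\to\infty$ gives $\limsup\|X_G(1-\Pi_R)\|\le\|X\|$.

Finally, $M_R$ is the copy of a finite-range kernel $Y$ on the tree, and $Y\succeq2c$ by Lemma 9. Take $X=\|Y\|-Y$, which has norm at most $\|Y\|-2c$. ∎

### 5.4. Many clusters

For a type $t$, define an operator on $\ell^2(\mathcal S_0)$ by
$$(\partial_tf)(S)=|t|^{-1/2}\sum_{U\in t,\ U\cap S=\emptyset}f(S\cup U).$$

**Lemma 11.** There are $R_*\ge r_0$ and $c_1,C_1>0$ such that eventually, for all $f$,
$$\langle f,Mf\rangle\ge c_1\|f\|^2-C_1\sum_{t\in\mathcal T_{R_*}}\|\partial_tf\|^2.$$

*Proof.* Let $\|f\|=1$. Choose an integer $m$ with $c^kk^2/m+2C_0k/\sqrt m<c^k/2$, and put $R_*=3^mr_0$.

Call a set *$R$-separated* if no two of its sites are at a distance in $(R,3R]$. Each set is separated for all but at most $k^2$ of the scales $R=3^ir_0$, $0\le i<m$. So for one of these scales, the restriction $g$ of $f$ to separated sets satisfies $\|f-g\|^2\le k^2/m$.

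A separated set splits uniquely into *clusters* of diameter at most $R$, at mutual distances above $3R$. Let $S,S'$ be separated. Since $R+2r_0\le3R$, each cluster of one is within distance $r_0$ of at most one cluster of the other. By (5), $M(S,S')=0$ unless they have the same number $j$ of clusters, and in that case
$$M(S,S')=\sum_{\sigma\in\mathfrak S_j}\prod_{a=1}^jM_R(S_a,S'_{\sigma(a)}).$$

For $S_1,\dots,S_j\in\mathcal C_R$, put $g_j(S_1,\dots,S_j)=f(\bigcup_a S_a)$ if their mutual distances exceed $3R$, and $0$ otherwise. Then
$$\|g\|^2=\sum_{j=0}^k\frac{\|g_j\|^2}{j!},\qquad\langle g,Mg\rangle=\sum_{j=0}^k\frac{\langle g_j,M_R^{\otimes j}g_j\rangle}{j!}.$$

By Lemma 10, the projection $(1-\Pi_R)^{\otimes j}$ commutes with $M_R^{\otimes j}$, and $M_R^{\otimes j}\succeq c^j$ on its range. Writing $\Pi_R^{(a)}$ for $\Pi_R$ in the $a$th factor, we obtain
$$M_R^{\otimes j}\succeq c^k-(1+C_0^k)\sum_{a=1}^j\Pi_R^{(a)}.$$

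Define $\partial'_t$ like $\partial_t$, but summing only over $U$ with $\operatorname{dist}(U,S)>3R$. By the symmetry of $g_j$,
$$\sum_j\frac1{j!}\sum_a\|\Pi_R^{(a)}g_j\|^2=\sum_{j\ge1}\sum_{t\in\mathcal T_R}\frac{\|(e_t^*\otimes1)g_j\|^2}{(j-1)!}\le\sum_{t\in\mathcal T_R}\|\partial'_tf\|^2.$$
The matrix $\partial_t-\partial'_t$ has $O(1)$ nonzero entries in each row and column, each of size $O(n^{-1/2})$. Therefore
$$\langle g,Mg\rangle\ge c^k(1-k^2/m)-2(1+C_0^k)\sum_{t\in\mathcal T_{R_*}}\|\partial_tf\|^2-o(1).$$
The error is uniform in $f$, since only $m$ scales occur. Finally, $|\langle f,Mf\rangle-\langle g,Mg\rangle|\le2C_0k/\sqrt m$. Take $c_1=c^k/2$ and $C_1=2(1+C_0^k)$. ∎

### 5.5. Correcting the trivial directions

We now add a small global fluctuation to the frequency of each type. Put $\Lambda=kC_1/c_1$, and let $\Pi$ be $\Pi_{R_*}$ extended by zero to $\ell^2(\mathcal S)$. Define $\beta=\alpha+\gamma$, where
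$$\gamma(S)=\frac\Lambda2\sum_{t\in\mathcal T_{R_*}}\frac{\#\{(U,U')\in t\times t:\ S=U\sqcup U'\}}{|t|}=O(1/n).$$

**Lemma 12.** $\|K_\beta-K-\Lambda\Pi\|=O(n^{-1/2})$.

*Proof.* Given $S,S'\in\mathcal S$, join two sites of $S\cup S'$ when their distance is at most $R_*$. Let $p$ be the number of components. Let $p_1$ count those that miss $S$, and $p_2$ those that miss $S'$.

A subset $U\subset S\cup S'$ meets one component if $\alpha(U)\ne0$, and at most two if $\gamma(U)\ne0$. By Lemma 7, each nonzero term of $(K_\beta-K)(S,S')$ has at least $\max(1,p-1)$ factors $\gamma$.

For fixed $(p,p_1,p_2)$, there are $O(n^{p_1})$ such entries in a row and $O(n^{p_2})$ in a column. By the Schur test, this part of $K_\beta-K$ has norm
$$O\big(n^{(p_1+p_2)/2-\max(1,p-1)}\big).$$
We have $p_1+p_2\le p$, and $p_1=p_2=0$ when $p=1$. So the bound is $O(n^{-1/2})$ unless $p=p_1+p_2=2$.

In that case the two components are $S$ and $S'$ themselves. Then $K(S,S')=0$ and $K_\beta(S,S')=\gamma(S\cup S')$. The only possible split of $S\cup S'$ into two sets of diameter at most $R_*$ is $\{S,S'\}$, so $\gamma(S\cup S')=\Lambda\Pi(S,S')$. The remaining nonzero entries of $\Pi$ have $p=1$ and contribute norm $O(1/n)$. ∎

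*Proof of Proposition 6.* By (6) and Lemma 12, $M_\beta=\Gamma(K+\Lambda\Pi)+o(1)$ in norm. The tensor $\iota_jf$ is symmetric, and $(e_t^*\otimes1)\iota_j=\iota_{j-1}\partial_t$. The binomial expansion therefore gives
$$\langle f,\Gamma(K+\Lambda\Pi)f\rangle=\sum_{l=0}^k\frac{\Lambda^l}{l!}\sum_{t_1,\dots,t_l}\langle\partial_{t_1}\cdots\partial_{t_l}f,\ M\,\partial_{t_1}\cdots\partial_{t_l}f\rangle.$$

Put $a_l=\sum_{t_1,\dots,t_l}\|\partial_{t_1}\cdots\partial_{t_l}f\|^2$, so that $a_0=\|f\|^2$ and $a_{k+1}=0$. By Lemma 11, the right side is at least
$$\sum_{l=0}^k\frac{\Lambda^l}{l!}(c_1a_l-C_1a_{l+1})=c_1a_0+\sum_{l=1}^k\frac{\Lambda^{l-1}}{(l-1)!}\Big(\frac{c_1\Lambda}l-C_1\Big)a_l\ \ge\ c_1\|f\|^2.$$
So eventually $M_\beta\succeq0$, and $\mathbb E_\beta$ is a pseudoexpectation. Since $\gamma=O(1/n)$,
$$\mathbb E_\beta h_G=\mathbb E_\alpha h_G+O(1/n)=\mathbb E_\mu h+O(1/n).\qquad∎$$

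## 6. Proof of Theorem 1(a) and (c)

If (a) failed, there would be a sequence as in Section 5 along which $\operatorname{SoS}_{2k}(G,h)<\operatorname{Ram}_d(h)-\varepsilon$. This contradicts Propositions 5 and 6.

For (c), work in the pairing model, where covering maps are defined on half-edges. The set of pseudoexpectations does not depend on $G$. Also $|\tilde{\mathbb E}F|\le\|F\|_\infty$ when $F$ depends on at most $k$ coordinates. So switching two pairs changes $\operatorname{SoS}_{2k}(G,h)$ by $O(1/n)$. By the switching form of Azuma's inequality [Wor, Theorem 2.19], this value is within $o(1)$ of its mean with high probability.

For fixed $g\geq3$, the pairing has girth at least $g$ with probability bounded away from zero [Wor]. Conditioned on being simple, it has $\lambda(G)\le\rho+\eta$ with high probability, by Friedman's theorem [Fri]. Thus (a) and (b) apply with probability bounded away from zero. Their bounds pass to the mean up to $o(1)$. As $\varepsilon$ is arbitrary, they hold with high probability. Conditioning on simplicity gives the uniform model. ∎

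## 7. Proofs of the corollaries

Let $H$ be a nonnegative integer matrix with row sums $d$, reversible with respect to a probability vector $\pi$. Label $o$ according to $\pi$. Extend outward uniformly at random, so that each vertex labelled $i$ has exactly $H_{ij}$ neighbours labelled $j$. Reversibility makes this a process.

The root label determines the labelled tree up to isomorphism, so every observable is almost surely a function of $x_o$. The process is therefore Ramanujan if the eigenvalues of $H$ on mean-zero functions lie in $[-\rho,\rho]$. These are the tree versions of the planted models in [BBKMW, KY].

*Proof of Corollary 2.*

**Part 1.** By (2), $\mu_x$ is Ramanujan for every labelling $x$ of the multigraph.

**Part 2.** Put $a=\lceil N/2\rceil$ and $a'=\lfloor N/2\rfloor$, and take
$$H=\begin{pmatrix}d-a&a\\a'&d-a'\end{pmatrix}.$$
Its nontrivial eigenvalue is $-\lfloor\rho\rfloor$, and the process cuts an edge with probability $2aa'/(dN)$.

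For the upper bound, take a Ramanujan process with labels $\pm1$, and let $Af=\sum_{w\sim o}f_w$ act on observables. Then $0\preceq A+\rho\preceq d+\rho$. Since $x_o\cdot Ax_o\in d+2\mathbb Z$, we have $|(A+\rho)x_o|\ge\Delta$ pointwise. Thus
$$\Delta^2\le\|(A+\rho)x_o\|^2\le(d+\rho)\big(\langle x_o,Ax_o\rangle+\rho\big).$$
The cut probability is $\frac12-\langle x_o,Ax_o\rangle/(2d)$, which gives the bound.

If $d-1$ is a square, then $N=d+\rho$ and $\Delta=N\bmod 2$, so the two bounds agree. Finally, $\Delta=0$ exactly when $d-1$ is an odd square.

**Part 3.** Use labels $0,1$ and $h=x_o\prod_{w\sim o}(1-x_w)$. The substitution $z_v=x_v\prod_{w\sim v}(1-x_w)$ turns a degree-$2k(d+1)$ pseudoexpectation into a degree-$2k$ one satisfying all constraints $z_uz_v=0$, with the same objective value. Conversely, under these constraints $h_G(z)$ reduces to $\frac1n\sum_v z_v$. So the constrained relaxation has limit $\operatorname{Ram}_d(h)$.

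The lower bound comes from the matrix $H$ with rows $(0,d)$ and $(\lfloor\rho\rfloor,d-\lfloor\rho\rfloor)$. For the upper bound, $h_oh_{o'}=0$, so $p=\mathbb Eh$ satisfies $p^2\le\frac\rho d\,p(1-p)$.

**Part 4.** Apply the Ramanujan inequality to each colour indicator and sum. An edge is monochromatic with probability at least $\frac1q-\frac\rho d\cdot\frac{q-1}q$. This is positive when $d\ge4(q-1)^2-1$.

For $d=(q-1)(4q-5)$, let $H$ be the $q\times q$ matrix with zero diagonal and all other entries $a=4q-5$. Its nontrivial eigenvalue is $-a$, and $\rho^2=a^2+a-4\ge a^2$. So the SoS limit is $1$.

This conclusion passes from $d+1$ to $d$. For even $n$, a random $(d+1)$-regular graph is contiguous to the edge-disjoint union of a random $d$-regular graph and a random perfect matching [Wor, Section 4]. Deleting the matching cannot increase the pseudoexpected number of monochromatic edges. ∎

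*Proof of Corollary 3.* Fix a small $\delta>0$, and let $d$ be the least even integer with $d\ge a/(1-\delta)^4$. Generate a $d$-regular pairing by repeatedly joining two uniformly random unpaired half-edges, and consider the first $\lfloor(1-\delta)dn/2\rfloor$ steps. Call a vertex *low* at a step if it has fewer than $1-\delta$ times the average number of unpaired half-edges.

Each ordered pair of distinct non-low vertices comes next with probability at least $(1-\delta)^2/n^2$. So we can couple the pairing with independent *proposals*, as follows. At each step, with probability $(1-\delta)^2$, a uniform ordered pair of vertices is proposed. It becomes an edge whenever its vertices are distinct and not low. Since $(1-\delta)^3d>a$, we can also couple $G(n,a/n)$ to lie within the proposals with high probability.

At each step, the unpaired half-edges form a uniformly random subset, with at least $\delta d$ per vertex on average. By the hypergeometric Chernoff bound, a vertex is low with probability at most $\xi=e^{-\delta^3d/2}$. These events are negatively correlated, so the expected excess of the number of low vertices over $\xi n$ is at most $\sqrt n$. Summing over steps and applying Azuma's inequality, with high probability at most $\xi dn+o(n)$ proposals fail.

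Take the pseudoexpectation for the pairing given by Corollary 2(3), and replace $z_v$ by $0$ at one endpoint of each failed proposal. The result is feasible for $G(n,a/n)$ and has value at least
$$\Big(\frac{\lfloor\rho\rfloor}{d+\lfloor\rho\rfloor}-\xi d-o(1)\Big)n.$$
For small $\delta$ and large $a$, this exceeds $(2-\varepsilon)n/\sqrt a$. ∎
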